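\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{rem}[theorem]{Remark}
\newcommand{\tf}{\textsc{f}}
\newcommand{\bbE}{\mathbb E}
\newcommand{\bbP}{\mathbb P}
\newcommand{\bbQ}{\mathbb Q}
\newcommand{\bbR}{\mathbb R}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\bE}{\mathbf E}
\newcommand{\bP}{\mathbf P}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\gb}{\beta}
\newcommand{\go}{\omega}
\newcommand{\gl}{\lambda}
\newcommand{\gL}{\Lambda}
\newcommand{\gep}{\varepsilon}
\newcommand{\ind}{\mathbf 1}
\newcommand{\med}{\mathsf m}
\newcommand{\hW}{\widehat W}

\title[Pinning with bulk disorder]{Marginal relevance of bulk disorder for pinning on a defect line}
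\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study a directed polymer in dimension $1+d$ which is attracted by a defect line and interacts with a Gaussian environment filling the whole space. Without the environment, an arbitrarily weak line pins the polymer when $d\le 2$, and $d=2$ is marginal. It was predicted in the 1990s that in the marginal dimension bulk disorder creates a depinning transition. We prove this prediction: when $d=2$, the critical point is positive for every positive intensity of disorder. We also show that when $d\ge 3$ it is bounded away from zero uniformly in the intensity of disorder.
\end{abstract}
\maketitle

\section{Introduction}

Pinning on a defect line is one of the few phase transitions for which the effect of disorder can be analyzed rigorously \cite{Gia}. When the disorder sits on the line, we know whether it moves the critical point even in the marginal cases, where the Harris criterion gives no answer. A shift was proved for the renewal exponent $1/2$ in \cite{GLT}, and a necessary and sufficient condition was found in \cite{BL}. Following \cite{LS}, Lacoin \cite{Lac16} proved a shift in the marginal case for heavy-tailed environments.

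\medskip

Much less is known when the disorder fills the space around the line. This describes a flux line attracted by a columnar defect in a superconductor with point impurities. The defect encourages the polymer to stay and the impurities encourage it to wander. The physical case, transversal dimension two, is marginal for both effects: the pure walk is barely recurrent, and bulk disorder is barely relevant. This leads to the question:
\begin{center}
Does bulk disorder shift the critical point in the marginal dimension?
\end{center}
Tang and Lyuksyutov \cite{TL}, Balents and Kardar \cite{BK}, and Hwa and Nattermann \cite{HN} predicted that it does.

\medskip

We prove this prediction, at every temperature, for a polymer with Gaussian steps in a Gaussian environment. The annealed comparison behind the rigorous results above is of no use here. The model without the line is already in its strong disorder phase, and we have to show that two free energies, neither of them explicit, are exactly equal.

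\section{Model and results}

\subsection{Pinning with bulk disorder and phase transition}

Let $(\xi_n)_{n\ge1}$ be independent white noises on $\bbR^d$, with law $\bbP$, and let $\cF_t:=\sigma(\xi_n,\,n\le t)$. We fix a smooth $\varphi\ge0$ supported in the unit ball, with $\int\varphi^2=1$, and set $\go_n(x):=\int\varphi(x-y)\xi_n(dy)$. Let $p_t$ be the heat kernel. For $\gb,h\ge0$ and integers $0\le s<t$ we define
\begin{equation}
Z^h_{s,t}(x,y):=p_{t-s}(y-x)\,\bE\Big[\exp\Big(\gb\sum_{n=s+1}^t\go_n(B_{n-1/2})+h\sum_{n=s+1}^{t-1}\ind_{\{|B_n|\le1\}}\Big)\Big],
\end{equation}
where under $\bP$ the path $B$ is a Brownian bridge from $(s,x)$ to $(t,y)$. Polymers with Gaussian steps of this kind are studied in \cite{Mej,BaL}. We let the environment act at half-integer times because it yields the exact inequality
\begin{equation}\label{super}
Z^h_{r,t}(x,z)\ge Z^h_{r,s}(x,y)\,Z^h_{s,t}(y,z)\qquad\text{for all }x,y,z.
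\end{equation}
Indeed, as a function of $y$ each factor is the convolution of a positive measure with $p_{1/2}$. Hence the logarithm of the product plus $2|y|^2$ is convex. Bounding it below by a tangent plane, we see that the integral of the product is at least $(\pi/2)^{d/2}$ times its value at any point.

By \eqref{super} the free energy exists:
\begin{equation}
\tf(\gb,h):=\lim_{N\to\infty}\frac1N\bbE\log Z^h_{0,N}(0,0)=\sup_N\frac1N\bbE\log Z^h_{0,N}(0,0).
\end{equation}
It is convex and non-decreasing in $h$, and its derivative is the contact fraction. The critical point is
\begin{equation}
h_c(\gb):=\sup\{h\ge0\ :\ \tf(\gb,h)=\tf(\gb,0)\}.
\end{equation}
It is finite, since the polymer can stay near the line at a bounded cost per step. Classically, $h_c(0)=0$ if $d\le2$ and $h_c(0)>0$ if $d\ge3$ \cite{Gia}.

\subsection{Scaling heuristics and former results}

Suppose that a polymer of length $n$ wanders on the scale $n^\zeta$ and that its free energy fluctuates on the scale $n^\chi$. A weak line contributes $hn^{1-d\zeta}$, so it should have no effect when $1-d\zeta<\chi$. There is equality for the pure model with $d=2$, and also for the disordered model with $d=1$. In the latter case Basu, Sidoravicius and Sly \cite{BSS} proved that the critical point vanishes for exactly solvable models at zero temperature. See \cite{AY,ADS} for other results on defects with $d=1$.

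\medskip

For $d=2$, disorder placed on the line alone does not separate the quenched and annealed critical points \cite{AZ}. Bulk disorder lowers the free energy of the lattice polymer at all temperatures \cite{Lac10}, by an amount which is now known sharply \cite{BN}. However, the classical inequalities $2\chi\ge1-d\zeta$ and $\chi\ge2\zeta-1$ (see \cite{WA,Lac11}) allow $\chi=0$ and $\zeta=1/2$. We know of no earlier proof that $h_c>0$ in a strong disorder phase, in any dimension.

\subsection{Main results}

\begin{theorem}\label{main}
If $d=2$, then $h_c(\gb)>0$ for every $\gb>0$.
\end{theorem}

In higher dimension the pure model already has a delocalized phase. We show that no amount of disorder destroys it.

\begin{theorem}\label{high}
If $d\ge3$, then $\inf_{\gb\ge0}h_c(\gb)>0$.
\end{theorem}

\begin{rem}
The proof of Theorem \ref{main} gives no explicit lower bound on $h_c(\gb)$. It uses the Gaussian steps through shear invariance and the Gaussian environment through Ehrhard's inequality. The lattice model is not covered.
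\end{rem}

\subsection{Organization of the paper}

In Section \ref{sec:cg} a coarse graining reduces Theorem \ref{main} to an estimate on returns to the line when $h=0$ (Proposition \ref{returns}). In Section \ref{sec:count} we prove this estimate by counting near-optimal trajectories. The count needs a lower bound on fluctuations which holds for arbitrary boundary conditions (Proposition \ref{slope}). In Section \ref{sec:fluct} we deduce that bound from a power-law estimate for the point-to-point free energy (Proposition \ref{power}), which is proved in Section \ref{sec:power}. Theorem \ref{high} is proved independently in Section \ref{sec:high}.

\section{Coarse graining}\label{sec:cg}

\subsection{Notation and basic tools}

Until Section \ref{sec:high}, $d=2$ and $\gb>0$ is fixed. Constants $c,C$ may depend on $\gb$ and $\varphi$. We omit $h$ when $h=0$, and set
\[
G_{s,t}(x,y):=\log Z_{s,t}(x,y)-(t-s)\tf(\gb,0),\qquad W_{s,t}(x,y):=G_{s,t}(x,y)+\frac{|x-y|^2}{2(t-s)},
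\]
and $W_n:=W_{0,n}(0,0)$. Note that $\bbE W_n\le0$ and $\bbE W_n=o(n)$. Inequality \eqref{super} reads
\begin{equation}\label{superW}
W_{r,t}(x,z)\ge W_{r,s}(x,y)+W_{s,t}(y,z)-\Delta(x,y,z),\qquad \Delta:=\frac{(t-r)|y-\bar y|^2}{2(s-r)(t-s)},
\end{equation}
where $\bar y$ is the position at time $s$ of the chord from $(r,x)$ to $(t,z)$.

The \emph{deficit} of a sequence $(t_i,x_i)_{0\le i\le j}$ with increasing times is
\[
\cD:=G_{t_0,t_j}(x_0,x_j)-\sum_{i<j}G_{t_i,t_{i+1}}(x_i,x_{i+1})\ \ge0 .
\]
It increases when points are inserted. Let $\bP^\go$ be the polymer measure at $h=0$ between the two endpoints. The density of $(B_{t_i})_{0<i<j}$ under $\bP^\go$ is $e^{-\cD}$. We write $\bbQ$ for the joint law of the environment and the polymer, and also for the corresponding expectation. We set $\hW_{s,t}:=W_{s,t}(B_s,B_t)$.

\medskip

The law of $\go$ is invariant under time reversal and under shears, that is, deterministic translations of each $\go_n$. Hence the law of the field $W_{s,t}$ is invariant under separate translations of its two arguments. Let $\hat B$ be the deviation from the chord of a polymer from $(0,x)$ to $(n,y)$. For real $0\le s<t\le n$ and $v\in\bbR^2$, the Cameron--Martin formula gives
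\begin{equation}\label{tilt}
\log\bE^\go\big[e^{v\cdot(\hat B_t-\hat B_s)}\big]\le G'_{0,n}(x,y)-G_{0,n}(x,y)+\tfrac12|v|^2(t-s).
\end{equation}
Here $G'$ is computed in a sheared environment, and the shear does not depend on $(x,y)$.

\medskip

Let $Y$ be an a.s.\ finite supremum of variables $G_{s,t}(x,y)+\text{const}$, with $0\le s<t\le n$. It is a convex and $\gb\sqrt n$-Lipschitz function of the noise. By Ehrhard's inequality and Gaussian isoperimetry (\cite{Ehr}, \cite[Chapter 4]{Bog}),
\begin{equation}\label{ehr}
Y\text{ has the law of }\psi(\mathcal N),\text{ with $\psi$ convex, non-decreasing and $\gb\sqrt n$-Lipschitz},
\end{equation}
where $\mathcal N$ is a standard Gaussian. This way of using Ehrhard's inequality comes from \cite{PV}; see \cite{LX} for polymers. We write $\med(Y):=\psi(0)$ for the median and $\bar\Phi(s):=\bbP(\mathcal N\ge s)$. Convexity gives $\bbP(Y\le\med(Y)-a)\le\bbP(Y\ge\med(Y)+a)$. For $M\ge10$ and $0<a\le A$ it also gives
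\begin{equation}\label{interp}
\bbP(Y\ge\med(Y)+A)\le1/M\quad\Longrightarrow\quad\bbP(Y\ge\med(Y)+a)\le M^{-ca^2/A^2}.
\end{equation}
The fields $W_{s,t}$ are continuous and grow at most logarithmically (see \eqref{crude}), so suprema with a quadratic penalty are attained. Maximizers and near-maximizers are always selected measurably.

\subsection{Reduction to an estimate on returns}

\begin{proposition}\label{returns}
There exists $\gep\in(0,1)$ with the following property. For all positive integers $a,b$ there is $m$ such that, for $l$ large, with probability at least $1-l^{-a}$, every sequence $(t_i,x_i)_{0\le i\le m+1}$ with
\[
0\le t_i\le l^b,\qquad t_{i+1}-t_i\ge l,\qquad|x_i|\le1
\]
has deficit at least $l^\gep$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{main} from Proposition \ref{returns}]
For an integer interval $I$ we define its reward
\[
R(I):=2h+\max_{s<t,\ s,t\in I}\ \sup_{|x|,|y|\le1}\log\frac{Z^h_{s,t}(x,y)}{Z_{s,t}(x,y)}\ \le h|I|.
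\]
Rewards of disjoint intervals are independent. We fix an integer $b\ge4/\gep$ and take $m$ from Proposition \ref{returns} with $a=2b^2+1$. We fix $l_0$ large, set $l_{j+1}=l_j^b$, and take $h\le1/l_0$. An interval of $l_j$ points is \emph{bad} if its reward exceeds $l_j^{\gep/2}$. We show by induction that it is bad with probability at most $l_j^{-2b}$. This is clear for $j=0$.

Let $l=l_j$ and $L=l^b$, and split an interval $I$ of $L$ points into blocks of $l$ points. The probability that more than $2b$ blocks are bad is at most $(l^{b-1}l^{-2b})^{2b+1}$. So with probability at least $1-L^{-2b}$, at most $2b$ blocks are bad and the event of Proposition \ref{returns} holds in $I$. We assume both.

Consider a polymer with endpoints as in the definition of $R(I)$, and let $V$ be the number of blocks in which it has a contact. We condition on the first and last contact in each of these blocks and use the Markov property. This gives
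\[
Z^h_{s,t}(x,y)/Z_{s,t}(x,y)\le e^{2bl}\,\bE^\go\big[e^{l^{\gep/2}V}\big].
\]
If $V\ge2i(m+1)+2$, there are $i(m+1)+1$ contacts at mutual distance at least $l$. They form $i$ consecutive groups of $m+2$ contacts which share their endpoints, so their deficit is at least $il^\gep$. Summing over the contact times and integrating over the positions, we get for $i\ge1$
\[
\bP^\go\big(V\ge2i(m+1)+2\big)\le(\pi L)^{i(m+1)+1}e^{-il^\gep}\le e^{-il^\gep/2}.
\]
Thus $R(I)\le2+2bl+(2m+5)l^{\gep/2}\le l^2\le L^{\gep/2}$, which completes the induction.

The expected reward of an interval of $l_j$ points is therefore $o(l_j)$, and $\tf(\gb,h)=\tf(\gb,0)$.
\end{proof}

\section{Counting near-optimal trajectories}\label{sec:count}

For the pure model, a return after time $n$ has probability of order $1/n$. To prove Proposition \ref{returns} we have to gain a small power at each return. The gain comes from the following result, which is proved in Section \ref{sec:fluct}.

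\begin{proposition}\label{slope}
There exist $\kappa,p\in(0,1/2)$ such that for every large $n$ there is $n'\le n$ with the following property. If $g$ is an upper semicontinuous function on a compact subset of $\{|x|,|y|\le3n^2\}$, then $Y:=\max[g(x,y)+G_{0,n'}(x,y)]$ satisfies
\[
\bbP\big(Y\ge\med(Y)+n^\kappa\big)\ge p.
\]
\end{proposition}

In this section $b$ and $m$ are fixed and $L=l^b$. An event holds \emph{with overwhelming probability} (w.o.p.) if its complement has probability $O(L^{-a})$ for every $a$, uniformly in all parameters. We may intersect polynomially many such events.

\subsection{Rough bounds}

\begin{lemma}\label{rough}
Fix $\delta>0$. The following hold w.o.p.\ for all $0\le s<t\le L$.
\begin{itemize}
\item[(i)] If $s<r<t$, $|x|,|y|\le L$ and $|x-y|\le2(t-s)$, there is $z$ with $|z-x|\le(r-s)\log^2L$ such that $(s,x),(r,z),(t,y)$ has deficit at most $\log^3L$.
\item[(ii)] If $|x|,|y|\le1$ and $t-s\ge2$, then $|G_{s,t}(x,y)-G_{s,t}(0,0)|\le\log^5L$.
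\item[(iii)] If $L^\delta\le n\le\sqrt L$, $t-s\le n$, $|w|\le2L$ and $x,y$ are within distance $3n^2$ of $w$, then paths staying within distance $4n^2$ of $w$ contribute at least half of $Z_{s,t}(x,y)$.
\end{itemize}
\end{lemma}

\begin{proof}
By a union bound over unit cells, w.o.p.\ $\gb|\go_n(z)|\le\log(L+|z|)$ for all $n\le L$ and all $z$. Since the bridge has Gaussian tails, this implies
\begin{equation}\label{crude}
|W_{s,t}(x,y)|\le C(t-s)\log(L+|x|+|y|)\qquad\text{for all }x,y.
\end{equation}
It also implies (iii): the bridge exits with probability $O(e^{-cn^3})$, while the energy contributes a factor $e^{O(n\log L)}$.

By \eqref{crude}, a polymer with endpoints of norm at most $L^2$ is, at any given time, within $L^{3/2}$ of its chord with probability at least $1/2$. So some point there has deficit at most $C\log L$. For (i), let $r_j:=s+2^j(r-s)$, and let $J$ be the first index with $r_J\ge t$. Replace $r_J$ by $t$ and set $z_J:=y$. Going down from $j=J$, choose $z_{j-1}$ as above, at time $r_{j-1}$, for the polymer from $(s,x)$ to $(r_j,z_j)$. The deficit of $z:=z_0$ is at most $C\log^2L$. Let $v_j:=(z_j-x)/(r_j-s)$. By \eqref{crude},
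\[
\tfrac12(r_{j-1}-s)|v_j-v_{j-1}|^2\le\Delta(x,z_{j-1},z_j)\le C(r_{j-1}-s)\log L .
\]
Hence $|v_0|\le2+C\log^{3/2}L$, which proves (i). For (ii), apply (i) with $r=s+1$, move $x$ while keeping $z$ fixed, and use \eqref{super} and \eqref{crude}. Then do the same at the other end.
\end{proof}

\subsection{There are few valleys}

Fix $0\le t_0<\dots<t_{m+1}\le L$ with $n_i:=t_{i+1}-t_i\ge l$. For $x=(x_1,\dots,x_m)\in(\bbR^2)^m$, with $x_0=x_{m+1}=0$, we set
\[
f(x):=\sum_{i=0}^mW_{t_i,t_{i+1}}(x_i,x_{i+1}).
\]
By shear invariance, $f$ is a stationary field on $(\bbR^2)^m$.

\begin{lemma}\label{valleys}
Let $L^\delta\le n\le l^{1/4}$, and let $\cK$ be a compact set of configurations with $|x_{i+1}-x_i|\le n_i$ for all $i$. W.o.p., for each $1\le i\le m$, the set
\[
\{x_i\ :\ x\in\cK,\ f(x)\ge\textstyle\max_\cK f-n^{\kappa/2}\}
\]
meets at most $\log^3L$ cells of the grid $n^2\bbZ^2$.
\end{lemma}

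\begin{proof}
Fix $i$, take $n'$ from Proposition \ref{slope}, and condition on the noise outside the time window $(t_i,t_i+n']$. For a closed cell $z$, let $Y_z$ be the maximum of
\[
f(x)-G_{t_i,t_{i+1}}(x_i,x_{i+1})+G_{t_i,t_i+n'}(x_i,y)+G_{t_i+n',t_{i+1}}(y,x_{i+1})
\]
over $x\in\cK$ with $x_i\in z$, and $|y-x_i|\le n^2$. We ignore the cells for which there is no such $x$. By \eqref{super} and Lemma \ref{rough}(i), w.o.p.\ $Y_z$ is within $\log^3L$ of $\max\{f(x):x\in\cK,\ x_i\in z\}$. Up to a translation, $Y_z$ has the form considered in Proposition \ref{slope}.

Define $Y'_z$ in the same way, after replacing the noise of the window at distance more than $5n^2$ from the center of $z$ by an independent copy. We use one copy per cell. Then $Y'_z$ has the same conditional law as $Y_z$, and $|Y_z-Y'_z|\le1$ w.o.p.\ by Lemma \ref{rough}(iii). We split the cells into $121$ classes modulo $11$. Within a class, the $Y'_z$ are conditionally independent.

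Let $\psi$ be associated with $Y'_z$ by \eqref{ehr}, and let $\bar\Phi(s_p)=p$. By Proposition \ref{slope} and convexity, the slope of $\psi$ beyond $s_p$ is at least $n^\kappa/s_p$. Moreover $\bar\Phi(s+1/\log L)\ge c\bar\Phi(s)$ for $s\le\log L$. So with $\tau:=n^\kappa/\log^2L$, for every $y\in\bbR$,
\begin{equation}\label{hazard}
\bbP(Y'_z>y+\tau)\ge c\,\bbP(Y'_z\ge y)-\bar\Phi(\log L).
\end{equation}
Consider a class with more than $M:=\log^2L$ cells. We choose $y$ such that
\[
\sum_z\bbP(Y'_z>y)\le M\le\sum_z\bbP(Y'_z\ge y).
\]
By \eqref{hazard}, $\sum_z\bbP(Y'_z>y+\tau)\ge cM-1$. By Chernoff's bound, w.o.p.\ at most $2M$ of the $Y'_z$ exceed $y$, and at least one exceeds $y+\tau$. Hence at most $2M$ of them are within $\tau$ of their maximum. This concludes the proof, since $\tau\ge n^{\kappa/2}+\log^3L+2$.
\end{proof}

\subsection{Proof of Proposition \ref{returns}}

We take $\gep:=\kappa^2/400$. By Lemma \ref{rough}(ii), it is enough to exclude sequences with all $x_i=0$ and deficit at most $2l^\gep$. Fix the times. For $w\in(\bbR^2)^m$, let $\cE_w$ be the event that
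\[
f(w)\ge f(w+x)-\sum_{i=0}^m\frac{|x_{i+1}-x_i|^2}{2n_i}-2l^\gep\qquad\text{for all }x\in(\bbR^2)^m .
\]
By \eqref{super}, a deficit of at most $2l^\gep$ implies $\cE_0$. By stationarity, $\bbP(\cE_w)=\bbP(\cE_0)$.

Let $n_{i_*}$ be the longest gap, let $\sigma:=l^{\kappa/9}$, and set
\[
\cK:=\{x\ :\ |x_{i+1}-x_i|\le\sqrt{n_i\sigma}\ \text{ for all }i\ne i_*\},\qquad|\cK|=\prod_{i\ne i_*}\pi n_i\sigma .
\]
We bound the volume of $S:=\{w\in\cK:\cE_w\text{ holds}\}$ by using Lemma \ref{valleys} at two scales.

If $w\in S$, then $f(w)\ge\max_\cK f-4m^2\sigma-2l^\gep\ge\max_\cK f-l^{\kappa/8}$. By Lemma \ref{valleys} with $n=l^{1/4}$, w.o.p.\ $S$ is covered by $\log^{3m}L$ products of cells of side $\sqrt l$.

If $Q$ is such a product and $w\in S\cap Q$, then $f(w)\ge\max_{\cK\cap Q}f-4(m+1)-2l^\gep$. We apply Lemma \ref{valleys} with $n=l^{\kappa/100}$ to each of the polynomially many sets $\cK\cap Q$. W.o.p.\ each $S\cap Q$ is covered by $\log^{3m}L$ products of cells of area $l^{\kappa/25}$.

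Thus $|S|\le(l^{\kappa/25}\log^6L)^m$ w.o.p. Since $\bbE|S|=|\cK|\,\bbP(\cE_0)$, we obtain for every $a'$
\[
\bbP(\cE_0)\le l^{-\kappa m/15}\prod_{i\ne i_*}\frac1{n_i}+O(L^{-a'}).
\]
The sum of the first term over all choices of times is at most $(m+1)L^2(2\log L)^ml^{-\kappa m/15}$. This is smaller than $l^{-a}/2$ if $m$ is large enough. \qed

\section{Fluctuations with arbitrary boundary conditions}\label{sec:fluct}

\subsection{The fluctuation scale}

Let $\psi_n$ be associated with $W_n$ by \eqref{ehr}. We set
\[
\med_n:=\psi_n(0),\qquad\gl(n):=-\psi_n(-1),\qquad\gl^*(n):=1+\max_{k\le n}\gl(k).
\]
Since $\bbE W_n\le0$, convexity gives $-\gl(n)\le\med_n\le0$ and $\psi_n(-s)\ge-s\gl(n)$ for $s\ge1$. Together with \eqref{superW} this yields, for integers $M\ge1$,
\begin{equation}\label{lam}
\bbE|W_n|\le4\gl(n),\qquad\gl^*(Mn)\le CM\gl^*(n).
\end{equation}
Consider the polymer from $(0,0)$ to $(n,0)$. We apply \eqref{tilt} in the four coordinate directions with $|v|^2=(1+\gl(n))/(t-s)$. Jensen's inequality then gives
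\begin{equation}\label{displ}
\bbQ|B_t-B_s|\le C\sqrt{(t-s)(1+\gl(n))}.
\end{equation}

The next result is proved in Section \ref{sec:power}, since we know of no published statement that we could quote.

\begin{proposition}\label{power}
There exists $c_0>0$ such that $\gl^*(n)\ge n^{c_0}$ for all large $n$.
\end{proposition}

\subsection{Upper and lower bounds on the right tail}

We often use the following consequence of the second moment method.

\begin{lemma}\label{trials}
Let $E_1,\dots,E_M$ be independent events of probability $q\ge1/M$, and let $E'_i\subset E_i$ satisfy $\bbP(E'_i)\ge q/8$. Then $\bbP(\bigcup E'_i)\ge\frac{(Mq/8)^2}{Mq+M^2q^2}\ge\frac1{128}$.
\end{lemma}

The upper bound on the tail is a rare stretch argument in the spirit of \cite{GT}. Let
\[
W^\#_n:=\max_{x,y}\big[W_{0,n}(x,y)-2(|x|^2+|y|^2)/n\big].
\]

\begin{lemma}\label{tail}
For all integers $M,n\ge1$ we have $\bbP(W^\#_n\ge C\gl^*(3Mn))\le1/M$.
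\end{lemma}

\begin{proof}
Suppose that $\bbP(W^\#_n\ge u)\ge1/M$. Set $T=(M+2)n$ and $\gl^*=\gl^*(T)$. For $1\le i\le M$, let $E_i$ be the event that the copy of $W^\#_n$ in the window $(in,(i+1)n]$ is at least $u$. Let $(x_i,y_i)$ be its maximizer. Let $E'_i$ require in addition that $W_{0,in}(0,x_i)$ and $W_{(i+1)n,T}(y_i,0)$ are at least $-\gl^*$. Given the window, these two variables are independent and have their usual laws, so Lemma \ref{trials} applies. On $E'_i$ we have $W_T\ge u-2\gl^*$ by \eqref{super}, because the penalty in $W^\#_n$ covers the kinetic terms. By \eqref{lam}, $u\le C\gl^*$.
\end{proof}

The lower bound adapts Alexander's doubling argument \cite{Ale}.

\begin{lemma}\label{doubling}
Let $1\le k_0\le k/2$, $n=k-k_0$ and $\Theta\ge1+\gl(k_0)$. If
\[
\bbP(W_k>q)\le\frac{c\,k_0\Theta}{k(\Theta+\gl(2n))}
\]
with $c$ small enough, then $\med_{2n}\le2q+8\Theta+C\log k$.
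\end{lemma}

\begin{proof}
Let $r=C\sqrt{n(1+\gl(2n))}$. By \eqref{displ}, with probability at least $0.98$, paths with $|B_n|\le r$ give at least half of $Z_{0,2n}(0,0)$. In that case
\[
W_{2n}\le\max_{|x|\le r}W_{0,n}(0,x)+\max_{|x|\le r}W_{n,2n}(x,0)+C\log k.
\]
Let $x$ attain the first maximum, and let $x'$ be the point of $\sqrt{k_0\Theta}\,\bbZ^2$ closest to $kx/n$. By \eqref{superW}, $W_{0,k}(0,x')\ge W_{0,n}(0,x)+W_{n,k}(x,x')-\Theta$. We have $W_{n,k}(x,x')\ge-3\Theta$ with probability at least $0.99$. By a union bound over the possible $x'$, also $W_{0,k}(0,x')\le q$ with probability at least $0.99$. So the first maximum is at most $q+4\Theta$ with probability at least $0.98$. The same holds for the second.
\end{proof}

Taking $k_0=1$ and using Gaussian concentration, we get $\med_{2k-2}\le2\med_k+C\sqrt{k\log k}$. We iterate this along $k_i=2+2^i(k-2)$ and use $\med_n=o(n)$. This gives $\med_k\ge-C\sqrt{k\log k}$, and hence
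\begin{equation}\label{apriori}
\gl(k)\le C\sqrt{k\log k}\qquad(k\ge3).
\end{equation}

\begin{lemma}\label{plant}
There is $C_1\ge10$, and for every $K$ there is $C_2$, such that the following holds. Suppose that $C_1k_0\le k$, that $C_1\max(\gl(k_0),\log k)\le\gl(k)$, and that $\gl(j)\le1.6\,\gl(k)$ for all $j\le2k$. Then
\[
\bbP(W_k\ge K\gl(k))\ge(k_0/k)^{C_2}.
\]
\end{lemma}

\begin{proof}
Write $\gl=\gl(k)$ and take $\Theta=2\gl/C_1$. The threshold in Lemma \ref{doubling} is then at least $\eta:=c(k_0/k)^2$, and we may assume $\eta\le1/10$. Suppose that $\bbP(W_k>\med_k+\gl/20)\le\eta$. Then $\psi_k(0)-\psi_k(-1)\le\psi_k(1)-\psi_k(0)\le\gl/20$, so $\med_k\le-0.95\gl$. Lemma \ref{doubling} with $q=-0.9\gl$ gives $\med_{2n}\le-1.8\gl+C\gl/C_1$. For $C_1$ large this contradicts $\med_{2n}\ge-1.6\gl$. Hence $\bbP(W_k>\med_k+\gl/20)>\eta$. We conclude by \eqref{interp} with $a=\gl/20$ and $A=(K+1)\gl$.
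\end{proof}

To find scales satisfying these assumptions, we use majorants of the form
\begin{equation}\label{major}
\gL(n)=\max_k\gl(k)\min(1,n/k)^\gamma,\qquad0<\gamma\le3/5.
\end{equation}
Such a function is non-decreasing, and $\gL(Mn)\le M^\gamma\gL(n)\le M\gL(n)$ for $M\ge1$. Note that $2^\gamma\le1.6$. If $k$ attains the maximum for $\gL(n)$, then $\gL(k)=\gl(k)\ge\gL(n)$. If moreover $k>n$, then $\gL(j)=(j/k)^\gamma\gl(k)$ for all $j\in[n,k]$.

\begin{lemma}\label{good}
There exist $c>0$ and, for each $K$, a number $p(K)>0$ with the following property. For every large $n$ there is $k\le\sqrt n$ such that $\gl(k)\ge n^c$, $\gl^*(k)\le2\gl(k)$, and $\bbP(W_k\ge K\gl(k))\ge p(K)$ for all $K$.
\end{lemma}

\begin{proof}
We use \eqref{major} with $\gamma=3/5$. By Proposition \ref{power} and \eqref{apriori}, $j^{c_0}-1\le\gL(j)\le j^{0.55}$ for large $j$. So $\gL(n^{1/25})/\gL(n^{c_0/25})$ is at least a positive power of $n$. Let $M_0$ be a large constant. Then there is a power $j$ of $M_0$ in $[n^{c_0/25},M_0n^{1/25}]$ with $\gL(j)\ge C_1\gL(j/M_0)$.

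Let $k$ attain the maximum for $\gL(j)$. Then $j/M_0<k\le j^{12}\le\sqrt n$. We set $k_0=j/M_0$ if $k\le M_0j$, and $k_0=\lfloor k/M_0\rfloor$ otherwise. In both cases $\gl(k)=\gL(k)\ge C_1\gL(k_0)$ and $C_1\le k/k_0\le2M_0^2$. Lemma \ref{plant} applies.
\end{proof}

\subsection{Proof of Proposition \ref{slope}}

Take $k$ from Lemma \ref{good}, and set
\[
\gl=\gl(k),\qquad w=\sqrt{k\gl},\qquad J=\lceil\log^2n\rceil,\qquad n'=Jk,\qquad\tau=\gl/J^2.
\]
For a suitable $\kappa$ we have $\tau\ge n^\kappa$. Suppose that $\bbP(Y\ge\med(Y)+\tau)\le p$, with $p\le1/200$. Then $\bbP(|Y-\med(Y)|\ge\tau)\le2p$. Let $B$ be the polymer between the points $x_*,y_*$ which attain $Y$.

We first show that $B$ is nearly straight. At $(x_*,y_*)$, the difference $G'-G$ in \eqref{tilt} is at most $Y'-Y$, where $Y'$ has the law of $Y$. We use the four coordinate directions with $|v|^2=\tau/n'$. Since $6\sqrt{n'\tau}\le w$, we get for each $t$
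\begin{equation}\label{straight}
\bbQ(|\hat B_t|\ge w)\le10p+4e^{-\tau}.
\end{equation}

Consider a deterministic chord. Call the window $(jk,(j+1)k]$ \emph{high} if $W_{jk,(j+1)k}(x,y)\ge K\gl$ for some $x,y$ within distance $2w$ of the chord at the respective times. These events are independent. By Lemma \ref{tail} and \eqref{lam}, they have probability at most $1/100$ if $K$ is a large constant. There are $O(n^8)$ chords with endpoints in $\bbZ^2$ in the relevant range. So with probability tending to one, none of them has more than $J/10$ high windows. With \eqref{straight}, this gives an index $1\le j\le J-2$ for which, with $s=jk$ and $t=s+k$,
\[
\bbQ(\hW_{s,t}\ge K\gl)\le1/8+20p.
\]

Now define
\[
\cM:=\max_{x,y,z,z'}\Big[g(x,y)+G_{0,s}(x,z)-\frac{|z-z'|^2}{2k}+G_{t,n'}(z',y)\Big].
\]
We have $Y\le\cM+\hW_{s,t}+\cD$, where $\cD$ is the deficit of the polymer at times $s$ and $t$. Since $e^{-\cD}$ is a probability density and $w\le n$, \eqref{straight} shows that $\cD\le5\log n\le\gl$ outside an event of probability $20p+o(1)$. Hence
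\[
\bbP\big(\cM\ge\med(Y)-(K+2)\gl\big)\ge1/2.
\]
On the other hand, $Y\ge\cM+W_{s,t}(z,z')$ for the maximizing $z,z'$. The last term has the law of $W_k$ and is independent of $\cM$. So $\bbP(Y\ge\med(Y)+\gl)\ge p(K+3)/2$. This is a contradiction if $p<p(K+3)/2$. \qed

\section{Proof of Proposition \ref{power}}\label{sec:power}

In this section $N$ is large and $B$ is the polymer from $(0,0)$ to $(N,0)$. By \eqref{displ}, $\bbQ|B_t|\le CN$. The mean deficit is an entropy, so for any five or fewer intermediate times
\begin{equation}\label{meandef}
\bbQ[\cD]\le C\log N.
\end{equation}
We show that if $\gl^*$ grew slowly, then the polymer would lie in a sparse set determined by the past. This would force large fluctuations.

\subsection{Predictable sets cannot be sparse}

The next lemma is an adapted version of the Wehr--Aizenman bound \cite{WA}. Its events are assumed to be jointly measurable in $x$ and the noise.

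\begin{lemma}\label{crit}
Let $A(t,x)\in\cF_t$, for $0<t<N$ and $x\in\bbR^2$, be events of probability at most $q$. If $\sum_t\bbQ(A(t,B_t))\ge aN$, then $q\ge c(a)\gl^*(N^4)^{-4}$.
\end{lemma}

\begin{proof}
Write $\gl^*=\gl^*(N^4)$. Lemma \ref{tail} with $M=N$, together with the Lipschitz bound in \eqref{ehr}, gives $\mathrm{Var}(W_N)\le C(\gl^*)^2$.

For $K$ large, let $\rho=K\sqrt{\gl^*}$, and write $D(y,\rho)$ for the disk of center $y$ and radius $\rho$. We set
\[
S_t:=\{|x|\le\rho\sqrt N\ :\ A(t,x)\text{ holds}\},\qquad S'_t:=\{y\ :\ |S_t\cap D(y,\rho)|\ge a/4\}.
\]
Then $\bbE|S'_t|\le C(a,K)(\gl^*)^2Nq$. Given $\go$ and $B_{t\pm1/2}$, the point $B_t$ has a density bounded by one. So the event that $B_t\in S_t$, $|B_t-B_{t+1/2}|\le\rho-1$ and $D(B_{t+1/2},1)\not\subset S'_t$ has probability at most $a/4$. By \eqref{displ}, for $K$ large,
\[
\sum_t\bbQ\big(D(B_{t+1/2},1)\subset S'_t\big)\ge aN/2.
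\]
Let $I:=\sum_t\xi_{t+1}(S'_t)$. Since $S'_t$ is $\cF_t$-measurable, $I$ is centered and $\bbE I^2=\sum_t\bbE|S'_t|$. Gaussian integration by parts gives
\[
\bbE[IW_N]=\gb\sum_t\bbQ\Big[\int_{S'_t}\varphi(B_{t+1/2}-y)\,dy\Big]\ge caN.
\]
The result follows by the Cauchy--Schwarz inequality.
\end{proof}

\subsection{Faster than logarithmic growth}

\begin{lemma}\label{vsd}
We have $\tf(\gb,0)<\gb^2/2$.
\end{lemma}

\begin{proof}
We adapt the proof of \cite{Lac10}. As in \cite{GLT,Lac16}, it penalizes a statistic built on pairs of sites. Fix $\eta>0$, and let $R$ and then $n$ be large. Set
\[
X:=\sum_{1\le s<t\le n}\iint\frac{\ind\{t-s\le\sqrt n,\ |x-y|\le\sqrt{t-s}+2,\ |x|\le R\sqrt n\}}{t-s}\,\xi_s(dx)\,\xi_t(dy).
\]
Then $\bbE X^2\le CR^2n^2\log n$. Let $B$ be a free Brownian motion started in $[0,\sqrt n)^2$. Weighting $\bbP$ by the energy of $B$ shifts $\xi_s$ by $\gb\varphi(\cdot-B_{s-1/2})$. The shift adds to $X$ a linear term and a constant.

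The kernel of the linear term is bounded by $C\log n$ and has integral at most $Cn^{3/2}$, so its variance is $o(n^2)$. If $\max|B|\le R\sqrt n-1$, the constant is at least
\[
c\sum_{s\le n/2}\ \sum_{j\le\sqrt n}j^{-1}\ind\{|B_{s+j-1/2}-B_{s-1/2}|\le\sqrt j\}.
\]
This sum has mean of order $n\log n$ and variance $O(n^{3/2}\log^2n)$. So for $c'$ small, the event $A=\{X\ge c'n\log n\}$ has probability at most $\eta$ under $\bbP$. It has probability at least $1-2\eta$ under the shifted law, averaged over $B$.

Let $\mathcal Z$ be the partition function of length $mn$ with a free endpoint, divided by its mean. Write $\mathcal Z=\sum_z\mathcal Z_z$, where $z=(z_1,\dots,z_m)$ prescribes $B_{in}\in\sqrt n(z_i+[0,1)^2)$, and $z_0=0$. Let $g_i=\eta$ on the translate of $A$ by $((i-1)n,\sqrt nz_{i-1})$, and $g_i=1$ otherwise. Since $\bbE[1/g_i]\le2$, the Cauchy--Schwarz inequality and the Markov property give
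\[
\bbE\sqrt{\mathcal Z}\le\sum_z2^{m/2}\,\bbE\Big[\mathcal Z_z\prod_ig_i\Big]^{1/2}\le\Big(\sqrt2\sum_{y\in\bbZ^2}\min\big(3\eta,Ce^{-|y|^2/4}\big)^{1/2}\Big)^m.
\]
For $\eta$ small this is at most $2^{-m}$. We conclude by Jensen's inequality, since $Z_{0,mn}(0,0)\le e^{\gb^2mn/2}\mathcal Z$.
\end{proof}

\begin{lemma}\label{superlog}
We have $\gl^*(n)/\log n\to\infty$.
\end{lemma}

\begin{proof}
By Lemma \ref{vsd}, $\bbE e^{W_k}$ grows exponentially. Suppose that $\bbP(W_k\ge x)\le e^{-x}$ for all $k$ and all $x>0$. Then Gaussian concentration would give $\bbE e^{W_k}\le Ck$. Hence $\bbP(W_{k_0}\ge x_0)\ge e^{-\theta x_0}$ for some $k_0$, $x_0>0$ and $\theta<1$. By concatenation, there are $\delta>0$ and $k=O(\log N)$ such that
\begin{equation}\label{logplant}
\bbP(W_k\ge(1+2\delta)\log N)\ge N^{-1+\delta}.
\end{equation}

Suppose that $\gl^*(N^4)\le K\log N$ for infinitely many $N$. For these $N$, Lemma \ref{tail} and \eqref{interp} give, for every $a>0$ and $n\le N$,
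\begin{equation}\label{conc}
\bbP(W_n\ge\med_n+a\log N)\le N^{-c(a,K)}.
\end{equation}
We claim that $\med_t+\med_{N-t-k}\le\med_N-(1+\delta)\log N$ for all but $N^{1-\delta/2}$ values of $t\in[1,N-k-1]$. Otherwise we can select $N^{1-\delta}$ exceptional values with disjoint windows $(t,t+k]$. We apply Lemma \ref{trials}, with $E_t=\{W_{t,t+k}(0,0)\ge(1+2\delta)\log N\}$ and with $E'_t$ requiring in addition that $W_{0,t}(0,0)$ and $W_{t+k,N}(0,0)$ are at least their medians. This gives $\bbP(W_N\ge\med_N+\delta\log N)\ge1/128$, contrary to \eqref{conc}.

We sum the claim over $t$ and use $-K\log N\le\med_t\le0$. The average over $t$ of $\med_N-\med_t-\med_{N-t}$ is at least $(1+\delta-o(1))\log N$. So this quantity exceeds $(1+\delta/2)\log N$ for a fraction of the times $t$ which is bounded below.

Consider such a $t$. By \eqref{displ}, $|B_t|\le N^{1/2+\delta/16}$ with probability tending to one. So the deficit at time $t$ is at most $(1+\delta/4)\log N$ with probability tending to one. If also $W_N\ge\med_N$, then
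\[
W_{0,t}(0,B_t)+W_{t,N}(B_t,0)\ge W_N-\cD\ge\med_t+\med_{N-t}+\tfrac\delta4\log N.
\]
By time reversal, the events $A(t,x)=\{W_{0,t}(0,x)\ge\med_t+\frac\delta8\log N\}$ satisfy $\sum_t\bbQ(A(t,B_t))\ge cN$. By \eqref{conc}, this contradicts Lemma \ref{crit}.
\end{proof}

\subsection{Segments of the polymer}

From now on we assume, for a small $\gep>0$ chosen last, that
\begin{equation}\label{hyp}
\gl^*(N^4)\le N^\gep.
\end{equation}
We show that this fails for all large $N$, which proves Proposition \ref{power}. Let $\gL$ be the maximum of $\log N$ and of \eqref{major}, where $\gamma=1/5$ and $k$ is restricted to $k\le N^4$. The properties listed after \eqref{major} remain valid, those involving a maximizer whenever $\gL(n)>\log N$. We use Lemma \ref{tail} for $M\le N^3$, and the Lipschitz bound in \eqref{ehr} beyond. This gives
\begin{equation}\label{four}
\bbE(W^\#_n)_+^4\le C\gL(n)^4\qquad\text{for }n\le\sqrt N.
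\end{equation}

For $0<r<t<s<N$, let
\[
\Psi(z,x,z'):=G_{0,r}(0,z)-\frac{|x-z|^2}{2(t-r)}-\frac{|z'-x|^2}{2(s-t)}+G_{s,N}(z',0),\qquad\cM:=\max\Psi.
\]
Let $W^*$ be the value of $W_{r,s}$ at a maximizing pair $(z,z')$. It has the law of $W_{s-r}$, and $W_N\ge\cM+W^*$. Therefore
\begin{equation}\label{locopt}
\Psi\le\cM-\Delta\ \text{ everywhere},\qquad\Psi(B_r,B_t,B_s)\ge\cM-\Xi,
\end{equation}
where $\Xi:=\cD+\hW_{r,t}+\hW_{t,s}-W^*$ and $\cD$ is the deficit at times $r,t,s$.

\begin{lemma}\label{seg}
For $n\le\sqrt N$ and $K\ge2$, we have $\sum_{0<t<N-n}\bbQ(\hW_{t,t+n}\ge K\gL(n))\le CN/\log K$.
\end{lemma}

\begin{proof}
Write $\gL=\gL(n)$. Let $t_0<\dots<t_m$ be the times in $(0,N)$ of one residue class modulo $n$. We set $Y_i:=\max(1,\hW_{t_i,t_{i+1}}/\gL)$ and $H:=\sum_i\bbQ[\log Y_i]$. It is enough to prove that $H\le Cm$.

Let $z_i\in\bbZ^2$ index the cell of side $\sqrt{n\gL}$ which contains $B_{t_i}$, and let $z''_i:=z_{i+1}-2z_i+z_{i-1}$. Let $\pi_0$ be the probability on $\bbZ^2$ proportional to $(1+|z|)^{-3}$. Then $\pi(z):=\pi_0(z_0)\pi_0(z_1)\prod_i\pi_0(z''_i)$ is a probability on sequences of cells. For a deterministic sequence, \eqref{four} and independence bound the mean of $\prod_iY_i^4$, maximized over positions in these cells, by $C^m$. Hence $\bbQ[\pi(z)\prod_iY_i^4]\le C^m$. By Jensen's inequality, and since $m\ge\log N$,
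\[
4H\le Cm+3\sum_i\bbQ\big[\log(1+|z''_i|)\big]<\infty .
\]
By \eqref{locopt}, $|B_{t_{i+1}}-2B_{t_i}+B_{t_{i-1}}|^2\le4n\Xi$. So $(1+|z''_i|)^2\le CY_{i-1}Y_i(1+\zeta_i)$, where $\zeta_i=(\cD+|W^*|)/\gL$. The mean of $\zeta_i$ is bounded, by \eqref{lam} and \eqref{meandef}. This gives $4H\le Cm+3H$.
\end{proof}

\subsection{The contribution of one range of scales}

\begin{lemma}\label{level}
There are constants $K_1$ and $c_1>0$ with the following property. Let $l,L,M$ be integers with $16l\le L$, $M\ge10$, $ML\le N^{1/3}$ and $\bbP(W_l\ge K_1\gL(l))\ge2l/L$. Then there are events $A(t,x)\in\cF_{t-l}$ such that
\[
\bbP\big(A(t,x)\mid\cF_{t-2L}\big)\le M^{-c_1\gL(l)^2/\gL(ML)^2}\qquad\text{and}\qquad\sum_t\bbQ(A(t,B_t))\ge c_1N.
\]
\end{lemma}

\begin{proof}
Let $K$ be a large constant, $K_1=3K+4$ and $\rho=16\sqrt{KL\gL(3L)}$. We consider pairs $(r,t)$ with $0<r<s:=r+3L<N$ and $t\in[r+L,r+2L]$. Let $z_*(x)$ maximize $G_{0,r}(0,z)-|x-z|^2/2(t-r)$, and let $g_*(x)$ be the maximum. We define
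\[
U_t(x):=\max_{|z-z_*(x)|\le\rho,\ y\in\bbR^2}\Big[G_{0,r}(0,z)+G_{r,t-l}(z,y)-\frac{|x-y|^2}{2l}\Big].
\]
Let $u_t(x)$ be its conditional median given $\cF_r$. Let $V_t(x)$ and $v_t(x)$ be the time-reversed quantities, built from the times $t+l$, $s$ and $N$. We set
\[
A_r(t,x):=\{U_t(x)\ge u_t(x)+\gL(l)\}.
\]

\medskip\noindent\emph{Step 1: the event is rare.}
Let $n=t-l-r\ge8l$. Let $y_z$ be the position at time $t-l$ of the chord from $(r,z)$ to $(t,x)$. The bracket defining $U_t(x)$ is at most $g_*(x)+W_{r,t-l}(z,y)-|y-y_z|^2/2l$. Also $|y_z-y_{z_*}|\le\rho$. So $U_t(x)-g_*(x)$ is at most $6\rho^2/n$ plus a copy of $W^\#_n$ centered at $(z_*,y_{z_*})$. Choosing $(z,y)=(z_*,y_{z_*})$ shows that $u_t(x)\ge g_*(x)-\gl(n)$. By Lemma \ref{tail},
\[
\bbP\big(U_t(x)\ge u_t(x)+C\gL(ML)\mid\cF_r\big)\le1/M.
\]
By \eqref{interp}, $A_r(t,x)$ satisfies the required conditional bound.

\medskip\noindent\emph{Step 2: the free energy is large compared with the medians.}
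Fix $r$ and condition on the noise outside $(r,s]$. Let $\mu_t:=\sup_x(u_t(x)+v_t(x))$, which is finite by Step 1. Let $x_t$ attain $\mu_t$ up to an error of $1$. Among the $\lceil L/2\rceil$ times with the largest $\mu_t$, we select at least $L/2l$ in one residue class modulo $l$.

For such $t$, let $y_t$ and $y'_t$ be the positions at times $t-l$ and $t+l$ which attain $U_t(x_t)$ and $V_t(x_t)$. The events $E_t=\{W_{t-l,t}(y_t,x_t)\ge K_1\gL(l)\}$ are conditionally independent, because $y_t$ does not depend on the noise in $(t-l,s]$. Let $E'_t$ require in addition that
\[
U_t(x_t)\ge u_t(x_t),\qquad V_t(x_t)\ge v_t(x_t),\qquad W_{t,t+l}(x_t,y'_t)\ge-\gL(l).
\]
These conditions involve disjoint time windows, so Lemma \ref{trials} applies. On $E'_t$, \eqref{super} and convexity of the kinetic term give
\begin{equation}\label{big}
W_N\ge\mu_t+(K_1-2)\gL(l).
\end{equation}
Then \eqref{big} also holds at all times with a smaller $\mu_t$, and these are at least half of the times. So \eqref{big} has probability at least $1/256$ on average over $(r,t)$.

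\medskip\noindent\emph{Step 3: the polymer lies in the rare set.}
Let $\cD$ be the deficit at times $r,t-l,t,t+l,s$. By Lemma \ref{seg}, \eqref{lam} and \eqref{meandef}, if $K$ is large the following hold with probability at least $0.999$ on average over $(r,t)$:
\[
\cD\le K\log N,\qquad\hW_{t-l,t},\ \hW_{t,t+l}\le K\gL(l),\qquad\hW_{r,t},\ \hW_{t,s},\ -W^*\le K\gL(3L).
\]
In that case $\Xi\le4K\gL(3L)$. Replacing $B_r$ by $z_*(B_t)$ can only increase $\Psi(B_r,B_t,B_s)$. By \eqref{locopt}, both triples therefore satisfy $\Delta\le\Xi$. It follows that $|B_r-z_*(B_t)|\le8\sqrt{L\Xi}\le\rho$, and likewise at time $s$. Consequently
\[
W_N\le U_t(B_t)+V_t(B_t)+3K\gL(l).
\]
With \eqref{big}, this gives $(U_t-u_t)(B_t)+(V_t-v_t)(B_t)\ge2\gL(l)$ with average probability at least $1/400$. By time reversal, $A_r(t,B_t)$ has average probability at least $1/800$. For each $t$ we take $A(t,\cdot)=A_r(t,\cdot)$ with the best $r$. If no $r$ is admissible, we take the empty event.
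\end{proof}

\subsection{Summing over scales}

Let $C_1,C_2$ be given by Lemma \ref{plant} for $K=K_1$. We set $\theta=2C_1$, $I=\lceil4C_2\rceil$, $n_*=\lfloor N^{1/3}\rfloor$, and
\[
a_j:=n_*\wedge\min\{n:\gL(n)\ge\theta^j\gL(1)\},\qquad\nu_j:=\log\frac{a_{j+1}}{a_j},\qquad S_j:=\log\frac{a_{j+I+1}}{a_j}.
\]
We have $\gL(a_j)\le2\theta^j\gL(1)$ for all $j$. By \eqref{hyp}, $S_j=0$ for $j>\gep\log N$.

We also have $a_{I+1}=N^{o(1)}$. If $\gL(1)=\log N$, this follows from Lemma \ref{superlog}. Otherwise $\gL(n)=n^{1/5}\gL(1)$ up to some $k$ with $\gl(k)\ge\log N$, and $a_{I+1}$ is bounded. Hence
\[
\sum_{j\ge1}S_j\ge(I+1-o(1))\log n_* .
\]
Call $j\ge1$ \emph{good} if $S_j\ge4C_2\nu_{j-1}+C_3$, where $C_3$ is a large constant. The other indices contribute at most $4C_2\log n_*+C_3\gep\log N$ to the last sum. So for $\gep$ small there is a set $\mathcal J$ of good indices, all in one residue class modulo $I+1$, such that
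\[
\sum_{j\in\mathcal J}S_j\ge\frac{\log N}{4(I+1)}.
\]

Fix $j\in\mathcal J$, and let $l_j$ attain the maximum defining $\gL(a_j)$. Then $l_j\ge a_j$ and $\gl(l_j)=\gL(l_j)\ge C_1\gL(a_{j-1})$. On $[a_j,l_j]$ the function $\gL$ is proportional to $n^{1/5}$, while $\gL(a_{j+I+1})\le2\theta^{I+1}\gL(a_j)$. So if $C_3$ is large, then $l_j\le C_4a_j$, with $C_4:=(2\theta^{I+1})^5$. Lemma \ref{plant} with $k_0=a_{j-1}$ gives
\[
\bbP(W_{l_j}\ge K_1\gL(l_j))\ge C_4^{-C_2}e^{-S_j/4}.
\]
For $C_3$ large, Lemma \ref{level} thus applies with $L_j=\lfloor a_je^{S_j/2}\rfloor$ and $M_j=\lfloor e^{S_j/2}\rfloor$. Since $M_jL_j\le a_{j+I+1}$, it provides events $A_j(t,x)\in\cF_{t-l_j}$ of conditional probability at most $e^{-c_2S_j}$ given $\cF_{t-2L_j}$.

Let $\Sigma(t,x):=c_2\sum_{j\in\mathcal J}S_j\ind_{A_j(t,x)}$, and let $\Sigma_*:=c_2\sum_{j\in\mathcal J}S_j$. For $j<j'$ in $\mathcal J$ we have $2L_j\le l_{j'}$. So successive conditioning gives $\bbE e^{\Sigma(t,x)}\le2^{|\mathcal J|}\le N^\gep$. The events $A(t,x):=\{\Sigma(t,x)\ge c_1\Sigma_*/2\}$ therefore have probability at most $N^{\gep-c_3}$, where $c_3>0$ does not depend on $\gep$.

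On the other hand, $\Sigma\le\Sigma_*$ and $\sum_t\bbQ[\Sigma(t,B_t)]\ge c_1\Sigma_*N$. Hence $\sum_t\bbQ(A(t,B_t))\ge c_1N/2$. Lemma \ref{crit} and \eqref{hyp} give $N^{\gep-c_3}\ge cN^{-4\gep}$. For $\gep<c_3/5$ this fails when $N$ is large. This proves Proposition \ref{power}, and hence Theorem \ref{main}. \qed

\section{Proof of Theorem \ref{high}}\label{sec:high}

The next lemma is a stationary version of Willerton's inequality between spread and magnitude \cite{Wil}.

\begin{lemma}\label{spread}
Let $\mu$ be a positive stationary field on $\bbR^D$ such that $\mu(0)$ and $1/\mu(0)$ have all moments. For every centered Gaussian density $g$ we have $\bbE[\mu(0)/(g*\mu)(0)]\le1$.
\end{lemma}

\begin{proof}
Let $M=g*\mu$ and $\nu=\mu/M$. Since $g$ is positive definite, $(\bbE\nu(0))^2\le\int g(x)\bbE[\nu(0)\nu(x)]\,dx$. We bound $1/(M(0)M(x))$ by $\frac12(M(0)^{-2}+M(x)^{-2})$. By stationarity and the symmetry of $g$, the integral is then at most
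\[
\int g(x)\,\bbE\big[\mu(0)\mu(x)/M(0)^2\big]\,dx=\bbE\nu(0).\qedhere
\]
\end{proof}

Let $f(x)=e^{-|x|^2/2}$ and $u=2(e^h-1)$, so that $e^{h\ind_{\{|x|\le1\}}}\le1+uf(x)$. Then
\[
\frac{Z^h_{0,N}(0,0)}{Z_{0,N}(0,0)}\le\sum_{A\subset\{1,\dots,N-1\}}u^{|A|}\,\bE^\go\Big[\prod_{t\in A}f(B_t)\Big].
\]
Fix $A\ne\emptyset$, and let $g$ be the density of $(B_t)_{t\in A}$ under the Brownian bridge. Under $\bP^\go$ this vector has density proportional to $g\mu$. Here $\mu$ is a product of bridge expectations, and it is stationary on $(\bbR^d)^A$ by shear invariance.

Write $g(x)\prod_tf(x_t)=c_Ag_1(x)$, where $c_A=\bE[\prod_{t\in A}f(B_t)]$ and $g_1$ is a centered Gaussian density. Its covariance is strictly smaller than that of $g$, so $g=g_1*g_2$ for a centered Gaussian density $g_2$. We apply Lemma \ref{spread} to the field $g_1*\mu$:
\[
\bbE\,\bE^\go\Big[\prod_{t\in A}f(B_t)\Big]=c_A\,\bbE\Big[\frac{(g_1*\mu)(0)}{(g_2*g_1*\mu)(0)}\Big]\le c_A.
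\]
For $A=\{t_1<\dots<t_j\}$ and $t_0=0$, we have $c_A\le N^{d/2}\prod_{i=1}^j(t_i-t_{i-1})^{-d/2}$. If $u\sum_{n\ge1}n^{-d/2}\le1/2$, it follows that $\bbE[Z^h_{0,N}(0,0)/Z_{0,N}(0,0)]\le2N^{d/2}$. By Jensen's inequality, $\tf(\gb,h)=\tf(\gb,0)$, whatever the value of $\gb$. \qed

\begin{thebibliography}{99}
\bibitem{ADS} D. Ahlberg, M. Damron and V. Sidoravicius, Inhomogeneous first-passage percolation, \emph{Electron. J. Probab.} 21 (2016).
\bibitem{Ale} K. S. Alexander, A note on some rates of convergence in first-passage percolation, \emph{Ann. Appl. Probab.} 3 (1993).
\bibitem{AY} K. S. Alexander and G. Y{\i}ld{\i}r{\i}m, Directed polymers in a random environment with a defect line, \emph{Electron. J. Probab.} 20 (2015).
\bibitem{AZ} K. S. Alexander and N. Zygouras, Equality of critical points for polymer depinning transitions with loop exponent one, \emph{Ann. Appl. Probab.} 20 (2010).
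\bibitem{BaL} Y. Bakhtin and L. Li, Thermodynamic limit for directed polymers and stationary solutions of the Burgers equation, arXiv:1607.04864.
\bibitem{BK} L. Balents and M. Kardar, Disorder-induced unbinding of a flux line from an extended defect, \emph{Phys. Rev. B} 49 (1994).
\bibitem{BSS} R. Basu, V. Sidoravicius and A. Sly, Last passage percolation with a defect line and the solution of the slow bond problem, arXiv:1408.3464.
\bibitem{BL} Q. Berger and H. Lacoin, Pinning on a defect line: characterization of marginal disorder relevance and sharp asymptotics for the critical point shift, \emph{J. Inst. Math. Jussieu} 17 (2018).
\bibitem{BN} Q. Berger and S. Nakajima, Sharp behavior of the free energy for the two-dimensional directed polymer model, arXiv:2605.30707.
\bibitem{Bog} V. I. Bogachev, \emph{Gaussian measures}, American Mathematical Society, 1998.
\bibitem{Ehr} A. Ehrhard, Sym\'etrisation dans l'espace de Gauss, \emph{Math. Scand.} 53 (1983).
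\bibitem{Gia} G. Giacomin, \emph{Random polymer models}, Imperial College Press, 2007.
\bibitem{GLT} G. Giacomin, H. Lacoin and F. L. Toninelli, Marginal relevance of disorder for pinning models, \emph{Comm. Pure Appl. Math.} 63 (2010).
\bibitem{GT} G. Giacomin and F. L. Toninelli, Smoothing effect of quenched disorder on polymer depinning transitions, \emph{Comm. Math. Phys.} 266 (2006).
\bibitem{HN} T. Hwa and T. Nattermann, Disorder-induced depinning transition, \emph{Phys. Rev. B} 51 (1995).
\bibitem{Lac10} H. Lacoin, New bounds for the free energy of directed polymers in dimension $1+1$ and $1+2$, \emph{Comm. Math. Phys.} 294 (2010).
\bibitem{Lac11} H. Lacoin, Influence of spatial correlation for directed polymers, \emph{Ann. Probab.} 39 (2011).
\bibitem{Lac16} H. Lacoin, Marginal relevance for the $\gamma$-stable pinning model, arXiv preprint, 2016.
\bibitem{LS} H. Lacoin and J. Sohier, Disorder relevance without Harris criterion: the case of pinning model with $\gamma$-stable environment, arXiv:1610.06786.
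\bibitem{LX} Z. Liu and Z. Xie, Moments comparison inequalities for critical 2d stochastic heat flow, polymers and GMC, arXiv:2609.12820.
\bibitem{Mej} O. M\'ejane, Upper bound of a volume exponent for directed polymers in a random environment, \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 40 (2004).
\bibitem{PV} G. Paouris and P. Valettas, A Gaussian small deviation inequality for convex functions, \emph{Ann. Probab.} 46 (2018).
\bibitem{TL} L.-H. Tang and I. F. Lyuksyutov, Directed polymer localization in a disordered medium, \emph{Phys. Rev. Lett.} 71 (1993).
\bibitem{WA} J. Wehr and M. Aizenman, Fluctuations of extensive functions of quenched random couplings, \emph{J. Stat. Phys.} 60 (1990).
\bibitem{Wil} S. Willerton, Spread: a measure of the size of metric spaces, \emph{Internat. J. Comput. Geom. Appl.} 25 (2015).
\end{thebibliography}

\end{document}
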